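# Lagrangian vanishing spines and tête-à-tête twists in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Symplectic parallel transport collapses the Milnor fibre of a holomorphic function onto the singular fibre. A'Campo proposed that the set which is sent to the singular point should be a Lagrangian spine. We prove, in every dimension and for every real analytic Kähler metric, that this set is a countable union of compact pieces of $C^1$ Lagrangian submanifolds. For an isolated singularity it is a spine of the Milnor fibre, and it carries a canonical Lagrangian representative of each vanishing homology class. In the weighted homogeneous case the symplectic monodromy is a tête-à-tête twist along it.

## 1. Introduction

The Milnor fibre of an ordinary double point contains a distinguished Lagrangian sphere. It consists of the points that reach the singularity under symplectic parallel transport along a ray, and the monodromy is the Dehn twist along it.

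A'Campo, Fernández de Bobadilla, Pe Pereira and Portilla Cuadrado [AFPP21] described monodromies of plane curves by replacing this sphere with a tête-à-tête graph. They also observed that the Pham spine of $z_0^{a_0}+\dots+z_n^{a_n}$ is a Lagrangian vanishing spine in any dimension, and left the case of general hypersurface singularities open.

There is a canonical candidate, proposed in [A'C18] (see the account in [PS23]). For a germ $f$, it is the set $S_\tau$ of points of $f^{-1}(\tau)$ which reach the origin under parallel transport along the segment from $\tau$ to $0$. It is a section of the stable set of a degenerate gradient flow, so its structure is far from evident.

Portilla Cuadrado and Sigurðsson [PS23] described it for plane curves with a generic metric. Their method relies on resolution graphs and polar curves. In higher dimension the Čech cohomology of such stable sets is understood [NS02], but to our knowledge even the dimension of $S_\tau$ was unknown for general $f$. Other spines are available, such as the polyhedra which answer a question of Thom in [LM17], and Weinstein skeleta as in [Cas20]. They depend on auxiliary choices and do not describe what parallel transport collapses.

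Our main result is Theorem 5.2:

*For every holomorphic germ $f$ on $\mathbb C^{n+1}$, every real analytic Kähler metric and every small $\tau\ne0$, the set $S_\tau$ is a countable union of compact sets, each contained in a $C^1$ Lagrangian submanifold of $f^{-1}(\tau)$.*

No genericity is assumed, so the Euclidean metric is allowed. The singularity need not be isolated, and $\mathbb C^{n+1}$ may be replaced by any space which is smooth outside $f^{-1}(0)$.

For an isolated hypersurface singularity we deduce that $S_\tau$ is a spine of dimension exactly $n$, and that each vanishing class has a canonical Lagrangian representative (Theorem 6.1). For weighted homogeneous $f$ the monodromy is a symplectic tête-à-tête twist along $S_\tau$ (Theorem 6.3). We do not prove that $S_\tau$ is a polyhedron, and we do not construct on it the piecewise spherical metric of the Pham case.

The key step is a maximum principle for the distance between two gradient trajectories that remain in the same piece of a suitable subanalytic partition (Theorem 4.2). It takes the place of the stable manifold theorem, and it needs no hyperbolicity.

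The paper is organized as follows. Section 2 collects facts on subanalytic functions. Section 3 is auxiliary: it bounds the number of times that a trajectory can pass from one piece of a partition to another. Only Proposition 3.1 is used later, and its proof can be skipped on a first reading. The maximum principle is proved in Section 4 and the main theorem in Section 5. Section 6 treats vanishing cycles and twists.

## 2. Definable functions

*Definable* means globally subanalytic. We use analytic cell decomposition and uniform finiteness in definable families [vdD98, DM96]. We also use that a bounded definable function $\phi(b,h)$ which is continuous in $h$ is jointly continuous for $b$ outside a nowhere dense definable set [vdD98, Ch. 6, §2].

The letter $C$ denotes constants that may change from line to line. Inequalities between differentials are meant on every tangent vector. A *scale* is a positive definable function. For rational $\alpha>0$ put
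$$\chi(r)=r^\alpha/(1+r^\alpha).$$
Then $|d\chi|$ is comparable to $\min(r,1/r)^\alpha|d\log r|$. So an upper bound in terms of $d\chi$ remains true when $\alpha$ is decreased.

**Theorem 2.1** (Preparation, [Par94, LR97]; see [CM11, Theorem 2.4]). *Let finitely many definable functions $\phi(b,z)$ be given on a definable subset of $\mathbb R^m\times\mathbb R$. This set has a finite partition into analytic cells on which they are analytic. On each cell which is not a graph over its base,*
$$\phi=a(b)\,|z-\theta(b)|^{q}\,U(\mu_1,\dots,\mu_N),\qquad \mu_j=a_j(b)\,|z-\theta(b)|^{q_j}.$$
*The exponents are rational, and $\theta,a,a_j$ are definable and analytic. The function $\theta$ is common to all $\phi$ and its graph misses the cell. The $\mu_j$ are bounded, and $U$ is analytic and nowhere zero near the closure of the image of $(\mu_1,\dots,\mu_N)$.*

We may assume that each of $\theta,a,a_j$ is either zero or nowhere zero. If $\phi$ is bounded, then so is its leading monomial.

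**Lemma 2.2.** *Let $\mathcal B$ be a definable analytic manifold and $\phi(b,\rho)$ a definable function on $\mathcal B\times(0,\infty)$. After removing a nowhere dense definable set from $\mathcal B$, there are a finite set $\mathcal M$ of scales on $\mathcal B$ and $K>1$ with the following property. Call **zones** the components of the set where $\rho/\mathfrak m\notin[1/K,K]$ for all $\mathfrak m\in\mathcal M$. On each zone $\phi$ is analytic, is either zero or nowhere zero, and*
$$|d\phi|\le C|\phi|\Big(|d\log\rho|+\sum_{\mathcal M}|d\log\mathfrak m|\Big).$$
*If $\phi$ is bounded, there are also $\alpha$ and a bounded definable map $\Psi$ on $\mathcal B$ such that on each zone*
$$|d\phi|\le C\Big(|d\Psi|+\sum_{\mathcal M}|d\chi(\rho/\mathfrak m)|\Big).$$

*Proof.* Put in $\mathcal M$ the positive walls of the cells, and those of $|\theta|,|a|,|a_j|,|a|^{-1/q},|a_j|^{-1/q_j}$ which are defined and nonzero. Take $K\ge2$. In a zone, $|\rho-\theta|$ equals $\rho(1-\theta/\rho)$ or $|\theta|(1-\rho/\theta)$, where the quotient has modulus at most $1/2$. So there $\phi$ has the prepared form with $\theta=0$. Each bounded monomial is a bounded function of $b$ or has the form $\pm(\rho/\mathfrak m)^p$. Now differentiate. ∎

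The lemma remains true when $\mathcal M$ and $K$ are enlarged.

**Lemma 2.3** (Lifting). *Let finitely many definable functions $\phi$ be given on a definable subset of $\mathbb R^m\times\mathbb R^k$. This set has a finite partition into analytic cells $D$ with the following property. On the projection $D'\subset\mathbb R^m$ there are analytic scales $\mathfrak n_j$ and a bounded definable analytic map $\Psi$, such that each tangent vector $\delta$ of $D'$ has a lift $\tilde\delta$, at any point of $D$ above it, with*
$$|\tilde\delta\phi|\le C|\phi|\sum_j|\delta\log\mathfrak n_j|\ \text{ for all }\phi,\qquad |\tilde\delta\phi|\le C|\delta\Psi|\ \text{ for all bounded }\phi.$$

*Proof.* By induction it suffices to treat $k=1$, and graphs are trivial. On the other cells put $\zeta=|z-\theta|$. Write the bounded monomials of nonzero exponent as $\pm(\zeta/\mathfrak m_i)^{p_i}$. At the given point let $\mathfrak m$ be the $\mathfrak m_i$ which minimizes $|\log(\zeta/\mathfrak m_i)|$, or $\mathfrak m=1$ if there is none. Lift $\delta$ so that $\zeta/\mathfrak m$ is stationary.

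We have $|\log(\mathfrak m/\mathfrak m_i)|\le2|\log(\zeta/\mathfrak m_i)|$. As the monomials are bounded, this gives
$$(\zeta/\mathfrak m_i)^{p_i}\le C\min(\mathfrak m/\mathfrak m_i,\mathfrak m_i/\mathfrak m)^{|p_i|/2}.$$
Hence $|\tilde\delta(\zeta/\mathfrak m_i)^{p_i}|\le C|\delta\chi(\mathfrak m/\mathfrak m_i)|$ for small $\alpha$. Let $\Psi$ consist of all $\chi(\mathfrak m_j/\mathfrak m_i)$ and the bounded monomials of exponent zero. This proves the second inequality. The first follows from $\tilde\delta\log\zeta=\delta\log\mathfrak m$. ∎

**Corollary 2.4.** *Let $\phi(b,u)$ be definable, where $b\in\mathcal B$ and $u$ ranges over a sphere or a bounded open ball. The following hold outside a nowhere dense definable set.*

1. *If $\phi$ is bounded, then $|d_b\phi|\le C(1+|\nabla_u\phi|)\,|d\Psi|$ for a bounded definable map $\Psi(b)$.*
2. *$|d_b\phi|\le C(|\phi|+|\nabla_u\phi|)\sum_j|d\log\mathfrak n_j|$ for finitely many scales $\mathfrak n_j(b)$.*
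3. *There are definable functions $\theta_1(b)<\dots<\theta_p(b)$, called **levels**, with $\min_i|\phi-\theta_i|\le C|\nabla_u\phi|$. There is a bounded definable function $\psi(b,h)$, continuous and strictly increasing in $h$, such that $|\nabla_u\psi(b,\phi)|\ge1$ wherever $\nabla_u\phi\ne0$.*

*Proof.* For (1) and (2), apply Lemma 2.3 to $\phi$ and the coordinates of $u$, and write $d_b\phi(\delta)=\tilde\delta\phi-\langle\nabla_u\phi,\tilde\delta u\rangle$.

For (3), apply it to the coordinates of $u$ on the graph $h=\phi(b,u)$, over the base $(b,h)$. Consider a cell of top dimension. If it projects onto a graph $h=\theta(b)$, then $\nabla_u\phi=0$ on it, and we make $\theta$ a level. Otherwise we can lift $\partial_h$, which gives $1\le C_1|\nabla_u\phi|\,|\partial_h\Psi|$. By Theorem 2.1, $|\partial_h\Psi|\le C/\min_i|h-\theta_i|$ for suitable levels. Finally put
$$\psi=\frac h{1+|h|}+C_1\sum_j\int_{-\infty}^h|\partial_h\Psi_j|.$$
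This function is bounded and definable, because the $\Psi_j$ are bounded and piecewise monotone in $h$. ∎

Part (3) is Kurdyka's inequality [Kur98] with parameters. The shortcut used in the next proof is borrowed from [BGV13].

**Lemma 2.5** (Paths in boxes). *Let $\Sigma\subset\mathbb R^p\times\mathbb R^d$ be definable, and let $\phi_1,\dots,\phi_m$ be continuous definable functions on it. There is a finite definable partition of $\Sigma$ such that any two points $(c,x),(c,y)$ of one piece are joined by a path in the slice $\Sigma_c$ along which each $\phi_i$ stays between its values at the two ends. These paths form a definable family.*

*Proof.* For $m=0$ use a cell decomposition. For the inductive step, first apply the case $m-1$ with the value of $\phi_m$ as an additional parameter. This gives pieces $\Sigma^i$. Then apply the case $m-1$ to each $\Sigma^i$, with parameter $c$ only.

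Two points of a resulting piece are joined by a path in $\Sigma^i_c$ which has the required property for $\phi_1,\dots,\phi_{m-1}$. Let $x'$ be its last point with $\phi_m(x')=\phi_m(x)$. Let $y'$ be the first point from $x'$ on with $\phi_m(y')=\phi_m(y)$. Replace the portions from $x$ to $x'$ and from $y'$ to $y$ by the paths of the first application, along which $\phi_m$ is constant. ∎

## 3. Gradient trajectories and definable sets

Let $g$ be a definable analytic function on an open set $O\subset\mathbb R^d$, extended by zero outside $O$. A *trajectory* is a solution of $\dot x=-\nabla g(x)$ in $O$. We regard it as a curve $(t,x(t))$ in $\mathbb R\times\mathbb R^d$. An *arc* is a compact piece of a trajectory. Constants never depend on the trajectory.

**Proposition 3.1.** *For each definable $\Sigma\subset\mathbb R\times\mathbb R^d$, the set $\{t:(t,x(t))\in\Sigma\}$ has at most $C$ components.*

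Statements of this kind go back to the non-oscillation question in [KMP00]; see [GS13] for surfaces. We need the uniform bound, and we give a complete proof. The control function in Lemma 3.3 is modelled on those of [Kur98, KMP00].

### 3.1. Tubes

By Sard's theorem, almost every trajectory is transverse to the cells of a given decomposition. It then avoids the cells of codimension at least two, and meets those of codimension one at isolated times. Until the last paragraph of this section we consider only trajectories which are generic in this sense for the finitely many sets that occur. Differential inequalities therefore need only be checked outside nowhere dense sets. We also cut all trajectories at finitely many fixed times, so that distances to the time slices $Y_t$ of the sets in use are continuous.

We prove the following by induction on $e\le d-1$.

> $(P_e)$ Let $Y$ be closed and definable with $\dim Y\le e$, and let $\phi(t,x)$ be bounded and definable. Then $\int|\dot\phi|\,dt\le C$, where the integral is taken over the times at which $|\nabla_x\phi|\le1/\operatorname{dist}(x,Y_t)$.

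The numerator $1$ can be replaced by any constant. For $e=0$ the condition reads $\nabla_x\phi=0$. On each open cell where it holds, $\phi$ is a bounded piecewise monotone function of $t$. This proves $(P_0)$. From now on we assume $(P_{e-1})$.

Up to a set of smaller dimension and finitely many time slices, a definable set of dimension $e$ is a finite union of *sheets*. A sheet $Z$ is, after permuting the $x_i$, the graph of a definable analytic map on an open subset of $(t,x_1,\dots,x_{e-1})$-space, with bounded derivatives in $x$. We write its points as $a=(t,y)$. We may assume that there is a definable orthonormal frame $E(a):\mathbb R^{d+1-e}\to\mathbb R^d$ of the normal space of $Z_t$.

Let $Y$ be a closed definable set of dimension less than $e$ which contains the frontier of $Z$, and put $R=\operatorname{dist}(\cdot,Y_t)$. Given finitely many definable functions $\phi$ on $Z$, apply Theorem 2.1 in each of the variables $x_1,\dots,x_{e-1}$ and add the walls of the cells to $Y$. Then on $Z\setminus Y$ these functions are analytic and
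$$|\nabla_y\phi|\le C|\phi|/R.\tag{3.1}$$
We include the entries of $E$ among them. For small $\varepsilon_0$, each point of the *tube* $\{\operatorname{dist}(x,Z_t)<\varepsilon_0R\}$ then has a unique nearest point $y\in Z_t$. We write
$$x=y+E(a)\nu,\qquad \nu=\rho u,\qquad |u|=1.$$

An assertion holds *near $Z$* if it holds for arcs in the tube, for some $Y$ and $\varepsilon_0$. By enlarging $Y$ we can make any definable condition on $a$ constant along such arcs. From (3.1) and $(P_{e-1})$ we get
$$\int|\dot\Psi|\,dt\le C\quad\text{near }Z,\text{ for each bounded definable }\Psi(a).\tag{3.2}$$

Applying $(P_{e-1})$ to a piecewise linear cutoff of $\operatorname{dist}(x,Z_t)/(\varepsilon_0R)$ gives a second consequence. We call the tube defined by $\varepsilon_0/2$ the *half tube*.

> $(*)$ At most $C$ components of the intersection of a trajectory with the tube meet the half tube.

In Sections 3.2–3.4 we have $e\le d-1$, so $\rho>0$ along our arcs.

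### 3.2. Equations of motion

**Lemma 3.2.** *On some manifold, let $t$ and $\lambda>0$ be functions, let $y$ and $\mathbf e$ be vector valued functions, and put $x=y+\lambda\mathbf e$. Suppose that*
$$\vartheta=\lambda\langle\mathbf e,dy\rangle+\tfrac12|\mathbf e|^2\lambda\,d\lambda$$
*satisfies $d\vartheta=dq\wedge dt$. Let $\delta$ and the dot denote tangent vectors with $\delta t=0$ and $\dot t=1$. Then*
$$\langle\dot x,\delta x\rangle-\delta q=\langle\dot y,\delta y\rangle+2\lambda\langle\dot{\mathbf e},\delta y+\mathbf e\,\delta\lambda\rangle+\lambda^2\langle\dot{\mathbf e},\delta\mathbf e\rangle+2\frac{\dot\lambda}{\lambda}\vartheta(\delta).$$

*Proof.* Evaluating $d\vartheta$ on the two vectors gives
$$\delta q=\delta\lambda\langle\mathbf e,\dot y\rangle-\dot\lambda\langle\mathbf e,\delta y\rangle+\lambda\langle\delta\mathbf e,\dot y+\dot\lambda\mathbf e\rangle-\lambda\langle\dot{\mathbf e},\delta y+\mathbf e\,\delta\lambda\rangle.$$
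Subtract this from the expansion of $\langle\dot x,\delta x\rangle$. ∎

We use two systems of coordinates in the tube.

**Polar coordinates.** The base point is $b=(a,\rho)$ and the fibre variable is $u$. On $Z$ we have $E^Tdy=w(a)\,dt$ for a definable map $w$. Lemma 3.2 applies with $\lambda=\rho$, $\mathbf e=Eu$ and $q=\rho\langle w,u\rangle$. For $\mathcal G=g+q$ it gives
$$-\delta\mathcal G=\langle\dot y,\delta y\rangle+\dot\rho\,\delta\rho+2\rho\langle\dot Eu,\delta y\rangle+\rho^2\langle\dot{\mathbf e},\delta\mathbf e\rangle.\tag{3.3}$$

**Ball coordinates.** Let $\mathfrak m$ be a scale on $Z$. For $a'=(t,y')\in Z$ and $r\ge0$, put $\rho=r\,\mathfrak m(a')$. Let $y\in Z_t$ be the solution nearest to $y'$ of
$$\Pi_{a'}(y-y')=-\tfrac12\big(|y-y'|^2+\rho^2\big)\nabla\log\mathfrak m(a'),\tag{3.4}$$
where $\Pi_{a'}$ is the orthogonal projection onto $T_{y'}Z_t$. Here and below, definable functions are extended by zero where they are undefined. Write
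$$(y,\rho)=(y',0)+\mathfrak m(a')\,\mathbf h,\qquad\mathbf h=(\mathbf h_1,r).$$
Equation (3.4) says that the form $\vartheta$ of this decomposition vanishes on time slices. So $\vartheta=Q(a',r)\,dt$ for a definable function $Q$. Put $G=\mathcal G+Q$. Lemma 3.2 and (3.3) give
$$\begin{aligned}-\delta G={}&\langle\dot y',\delta y'\rangle+2\mathfrak m\langle\dot{\mathbf h},\delta y'+\mathbf h\,\delta\mathfrak m\rangle+\mathfrak m^2\langle\dot{\mathbf h},\delta\mathbf h\rangle\\&+2\rho\langle\dot Eu,\delta y\rangle+\rho^2\langle\dot{\mathbf e},\delta\mathbf e\rangle.\end{aligned}\tag{3.5}$$

We use these coordinates only for bounded $r$, and only when $\mathfrak m$ is *small*. This means $\mathfrak m<\varepsilon R$, where $Y$ is as large and $\varepsilon$ as small as the argument requires. Once these choices are made, we shrink the tube so that this inequality holds either everywhere or nowhere along each arc.

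Apply (3.1) to $E$, $\mathfrak m$ and $\nabla\mathfrak m$. If $\mathfrak m$ is small, then after dilation by $1/\mathfrak m$ equation (3.4) is $O(\varepsilon)$-close in $C^1$ to the equation $y=y'$. So $a'$ and $U=ru$ are coordinates, and (3.2) also holds for functions of $a'$.

Moreover $\mathbf h_1$, $E(a)$ and $\log(\mathfrak m(a)/\mathfrak m(a'))$ are bounded functions of $(a',r)$, whose derivatives $\partial_r$ and $\mathfrak m\nabla_{y'}$ are $O(\varepsilon)$. By Corollary 2.4(1), their time derivatives are $O(|\dot\Psi_0|+\varepsilon|\dot r|)$ for a bounded definable map $\Psi_0(a')$.

**A common form.** Let $(b,u,\lambda,G,\Psi_0)$ stand either for $((a,\rho),u,\rho,\mathcal G,E)$ or for $(a',U,\mathfrak m,G,\Psi_0)$. Let $\nabla_b$ be the gradient along the time slices of the base. Let $W_0$ be the vector field on the base with $\dot t=1$ whose spatial velocity is normal to these slices. Taking $\delta$ tangent to the fibre and then to the base in (3.3) or (3.5), we obtain
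$$\begin{aligned}\dot u&=-\lambda^{-2}\nabla_uG+O(|\dot\Psi_0|+\varepsilon|\dot u|),\\ \dot b&=W_0-\nabla_bG+\lambda\,O(|\dot\Psi_0|+|\dot u|).\end{aligned}\tag{3.6}$$

Each argument below involves finitely many scales $\mathfrak n(b)$, bounded definable maps $\Psi(b)$ and nowhere dense subsets of the base. An arc is *admissible* if it avoids those subsets and
$$\lambda|\nabla_b\log\mathfrak n|\le C,\qquad\lambda|\nabla_b\Psi|\le C\varepsilon\tag{3.7}$$
along it. In ball coordinates, arcs are admissible when $\mathfrak m$ is small. In polar coordinates, Lemma 2.2 and (3.1) show that arcs contained in a zone are admissible near $Z$, for suitable $\mathcal M$ and large $K$. In both cases $\varepsilon$ can be made arbitrarily small without changing $C$.

Put $v=\lambda^{-2}|\nabla_uG|$, so that $|\dot u|\le C(v+|\dot\Psi_0|)$. For a definable function $\theta(b)$ put $W_\theta=W_0-\nabla_b\theta$. Corollary 2.4(2) gives
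$$|\nabla_b(G-\theta)|\le C\lambda\big(v+\lambda^{-2}|G-\theta|\big).\tag{3.8}$$
If the bounded map $\Psi$ includes the components of $\Psi_0$, it follows that
$$|\dot b-W_\theta|\le C\lambda\big(|\dot\Psi|+v+\lambda^{-2}|G-\theta|\big),\tag{3.9}$$
$$|\dot\Psi-W_\theta\Psi|\le C\varepsilon\big(|\dot\Psi|+v+\lambda^{-2}|G-\theta|\big).\tag{3.10}$$

### 3.3. A length estimate

**Lemma 3.3.** *In either system of coordinates there is a bounded definable map $\Psi_*(b)$ such that on admissible arcs*
$$\int(v+|\dot u|)\,dt\le C+C\int|\dot\Psi_*|\,dt.$$

*Proof.* Take the levels and the function $\psi$ of Corollary 2.4(3) for $G$, and put $\kappa=\psi(b,G)$. Choose $\Psi$, including $\Psi_0$, so that Corollary 2.4(1) holds for $\kappa$. Define $\eta(b,h)=|W_\theta\Psi|$, where $\theta$ is the level nearest to $h$. For $h=G$ we have $|G-\theta|\le C\lambda^2v$, so (3.10) gives
$$|\dot\Psi|\le2\eta+C\varepsilon v,\qquad\eta\le2|\dot\Psi|+C\varepsilon v.$$
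Where $v>0$, the number $N=|\nabla_u\kappa|=\lambda^2v\,\partial_h\psi$ is at least $1$. By (3.6) and the choice of $\Psi$,
$$\dot\kappa\le N(-v/2+C_1\eta)$$
for some $C_1\ge1$.

Put $\beta=\min\big(1,(\lambda^2\eta\,\partial_h\psi)^{-1}\big)$, so that $\beta N=\min(N,v/\eta)$. If $v\ge4C_1\eta$, then $\beta N\ge1$ and $\beta\dot\kappa\le-v/4$. Otherwise $\beta N\le4C_1$ and $\beta\dot\kappa\le4C_1^2\eta$. In both cases
$$\beta\dot\kappa\le-v/4+C\eta\le-v/5+C|\dot\Psi|.$$

Regard $\beta$ as a function of $(b,\kappa)$, equal to zero outside the range of $\psi$, and put $\Lambda(b,\kappa)=\int_{-\infty}^\kappa\beta$. On each of finitely many intervals, $\Lambda$ equals $0$, $\kappa$ or $h/(\lambda^2\eta)$ up to a function of $b$. So it is definable. It is also bounded and $1$-Lipschitz in $\kappa$.

Let $L=\Lambda(b,\psi(b,G))$. Apply Corollary 2.4(1) to $\Lambda$ where $v>0$, and to $L$ where $v=0$. We get a bounded definable map $\Psi_*$, including $\Psi$, such that
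$$\dot L\le-v/5+C|\dot\Psi_*|.$$
The function $L$ is bounded and continuous along admissible arcs, so we can integrate. ∎

**Lemma 3.4.** *Let $\mathfrak m$ be a scale on $Z$ and $A>0$. Near $Z$, the curve $\nu/\mathfrak m$ has length at most $C$ on arcs with $\rho\le A\mathfrak m$.*

*Proof.* If $\mathfrak m$ is small, then $U$ has bounded length by Lemma 3.3 and (3.2). The same follows for $\nu/\mathfrak m(a)=U\,\mathfrak m(a')/\mathfrak m(a)$. Otherwise $|\nabla_x(\nu/\mathfrak m)|\le C/R$, and $(P_{e-1})$ applies. ∎

### 3.4. Motion in a zone and between zones

For a finite set $\mathcal M$ of scales on $Z$ put
$$z_{\mathfrak m}=\chi(\rho/\mathfrak m),\qquad I=|\dot u|+\sum_{\mathcal M}|\dot z_{\mathfrak m}|.$$

**Lemma 3.5.** *Any finite set of scales can be enlarged to a set $\mathcal M$ such that, for small $\alpha$ and then large $K$, we have $\int I\,dt\le C$ near $Z$ on arcs contained in a zone.*

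*Proof.* We use polar coordinates. Let $\theta_1<\dots<\theta_p$ be the levels of $\mathcal G$. For the $i$-th gap put
$$\Delta_i=\frac{\theta_{i+1}-\theta_i}{\rho^2},\qquad\sigma_i=\frac{\mathcal G-\theta_i}{\theta_{i+1}-\theta_i}\ \text{ truncated to }[1/3,2/3].$$
Choose $\Psi$, including $\Psi_0$, so that Corollary 2.4(1) holds for all $\sigma_i$. Put $\eta_i=|W_{\theta_i}\Psi|$.

Where $1/3<\sigma_i<2/3$ we have $\Delta_i\le Cv$. There (3.6) and (3.10) give
$$\dot\sigma_i\le\frac v{\Delta_i}(-v/2+C\eta_i).$$
So there is $C_2$ such that $\dot\sigma_i\le0$ whenever $\Delta_i\ge C_2\eta_i$. In that case we call the gap *wide*. We enlarge $\mathcal M$ so that this condition is constant on each zone.

Suppose that some gaps are marked, and that along an arc each marked $\sigma_i$ either stays above $1/3$ or stays below $2/3$. The marked gaps divide the levels into blocks. Take the block just below the first marked gap of the second kind, or the last block if there is none. The distance from $\mathcal G$ to the nearest level of this block is at most $2\min_i|\mathcal G-\theta_i|$. Let $\Delta$ be the sum of the $\Delta_i$ inside the block. For each level of the block we get
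$$|\mathcal G-\theta_i|\le\rho^2(Cv+\Delta),\qquad\eta_i\le2|\dot\Psi|+C\varepsilon(v+\Delta).\tag{3.11}$$

Now mark the wide gaps. Their $\sigma_i$ are monotone, so the arc splits into at most $p$ arcs of the above kind. On each of them $\Delta\le C_2\sum\eta_i$, summed over the block. Then (3.11) gives $\Delta\le C(v+|\dot\Psi|)$. Fix a level $\theta$ of the block. By (3.9), each $z=z_{\mathfrak m}$ satisfies
$$|\dot z-B(a,z)|\le CK^{-\alpha}(v+|\dot\Psi|),$$
where $B=W_\theta z$ is a definable function of $(a,z)$.

The function $\Gamma(a,z)=\int_0^z\operatorname{sign}B(a,s)\,ds$ is definable, bounded and $1$-Lipschitz in $z$. By Corollary 2.4(1),
$$\dot\Gamma\ge|\dot z|-2|\dot z-B|-C|\dot\Psi_1|$$
for a bounded definable map $\Psi_1(a)$. Integrating and using (3.2), we get
$$\sum_{\mathcal M}\int|\dot z_{\mathfrak m}|\,dt\le C+CK^{-\alpha}\int(v+|\dot\Psi|)\,dt.$$
On the other hand, suppose that $\mathcal M$ contains the scales given by Lemma 2.2 for $\Psi$ and $\Psi_*$. Then Lemma 3.3 and (3.2) give
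$$\int(v+|\dot u|+|\dot\Psi|)\,dt\le C+C\sum_{\mathcal M}\int|\dot z_{\mathfrak m}|\,dt.$$
The constants $C$ multiplying the integrals do not depend on $K$. For large $K$ the two inequalities prove the lemma. ∎

We fix these data, and a constant $C_0$ which bounds $\int(v+|\dot\Psi|)\,dt$ on arcs contained in a zone. We may assume that the scales of $\mathcal M$ are in a fixed order.

**Lemma 3.6.** *Let $\mathfrak m\in\mathcal M$, and let $\mathfrak m^+$ be the next larger scale, or $\infty$ if there is none. There is $A>2K$ such that the following holds near $Z$. An arc with $\mathfrak m^+>KA\mathfrak m$ and $\rho<\mathfrak m^+/K$ passes between $\{\rho\le2K\mathfrak m\}$ and $\{\rho\ge A\mathfrak m\}$ at most $C$ times.*

*Proof.* **Choice of an annulus.** Put $\phi_i(a',r)=\theta_i+Q$, so that $G-\phi_i=\mathcal G-\theta_i$. Let $\ell>0$ be a number fixed at the end of the proof. Apply Lemma 2.2 to the functions $\partial_r\phi_i$. There is a finite list of intervals $J=[r_0,r_0\exp\ell]\subset(4K,\infty)$ such that, for each $a'$, one of them lies in a zone for these functions. Let $A$ exceed twice all their endpoints.

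If $\mathfrak m$ is not small, we conclude by applying $(P_{e-1})$ to $\min(\rho/\mathfrak m,A)$. So let $\mathfrak m$ be small. We may assume that one interval $J$ serves along the whole arc. On $J$ each $\partial_r\phi_i$ has constant sign, and
$$|\phi_i-c_i|\le C_J|\partial_r\phi_i|,\qquad\text{where }c_i(a')=\phi_i(a',r_0).\tag{3.12}$$
In the rest of the proof $C_J$ may depend on $J$, while $C$ does not. The symbols $v',\Psi',W',\varepsilon'$ refer to ball coordinates, and $\varepsilon'$ is chosen after $J$.

**Confinement to a block.** On $r\le r_0$ redefine $\sigma_i$ as the truncation of $(G-c_i)/(c_{i+1}-c_i)$. The two definitions agree at $r=r_0$. Choose $\Psi'(a')$, including the map $\Psi_0$ of the ball coordinates, so that Corollary 2.4(1) holds for these functions. Put
$$\Delta_i'=(c_{i+1}-c_i)/\mathfrak m^2,\qquad\eta_i'=|W'_{c_i}\Psi'|.$$
Mark the gaps which are wide in the zone above $\mathfrak m$ and satisfy $\Delta_i'\ge\eta_i'$. We may assume that the marking is constant along the arc.

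For a marked gap, $\dot\sigma_i\le0$ when $r>r_0$. When $r<r_0$ and $1/3<\sigma_i<2/3$, (3.10) and (3.6) give
$$|\dot\Psi'|\le3\Delta_i'+C_J\varepsilon'v',\qquad\dot\sigma_i\le\frac{v'}{\Delta_i'}\big(-v'/2+C_J|\dot\Psi'|\big)+C_J|\dot\Psi'|.$$
If the bracket is positive, the first inequality implies $v'\le C_J\Delta_i'$. So $\dot\sigma_i\le C_J|\dot\Psi'|$ in either case. By (3.2), the marked $\sigma_i$ have uniformly bounded variation. Thus the arc splits into boundedly many arcs, on each of which (3.11) holds for a fixed block whenever $r\ge r_0$.

**Crossing the annulus.** Consider one of these arcs at times when $r\in J$. For each level of the block, (3.8) in polar coordinates and (3.11) give
$$|\partial_r(G-\phi_i)|\le Cr\mathfrak m^2(v+\Delta).\tag{3.13}$$
Together with (3.11), (3.12) and $v\le v'/r$, this gives $|G-c_i|\le C_J\mathfrak m^2(v'+\Delta)$. Hence (3.10) yields
$$\eta_i'\le2|\dot\Psi'|+C_J\varepsilon'(v'+\Delta).$$
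By (3.7) for $\theta_{i+1}-\theta_i$, we have $\Delta_i\le C_J\Delta_i'$. So every unmarked gap satisfies $\Delta_i\le C_2\eta_i$ or $\Delta_i\le C_J\eta_i'$. Summing over the block, we obtain
$$\Delta\le C(v+|\dot\Psi|)+C_J(|\dot\Psi'|+\varepsilon'v').$$
Insert this and (3.13) in the radial component of (3.6), and use $v'\le C_J(|\dot r|+|\dot u|+|\dot\Psi'|)$. For small $\varepsilon'$ we get
$$\Big|\frac{\dot r}r+\frac{\partial_r\phi_i}{r\mathfrak m^2}\Big|\le\frac{|\dot r|}{2r}+C_3(v+|\dot\Psi|)+C_J|\dot\Psi'|,$$
where $C_3$ does not depend on $J$.

If $\partial_r\phi_i\le0$, each inward crossing of $J$ therefore satisfies
$$\ell\le2C_3C_0+2C_J\int|\dot\Psi'|\,dt.$$
If $\partial_r\phi_i\ge0$, the same holds for each outward crossing. Take $\ell=2C_3C_0+1$. Then (3.2) bounds the number of crossings. ∎

### 3.5. Proof of Proposition 3.1

We first show that $\int I\,dt\le C$ on all arcs near $Z$. Order the scales as $\mathfrak m_1<\dots<\mathfrak m_l$, and put $\mathfrak m_{l+1}=\infty$. We prove the bound for arcs with $\rho<\mathfrak m_i/K$ by induction on $i$. The case $i=1$ is Lemma 3.5.

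Assume the case $i$, and let $A$ be any constant. On an arc with $\rho\le A\mathfrak m_i$, Lemma 3.4 and (3.2) bound the integral of $I$ over the times when $\rho\ge\mathfrak m_i/(2K)$. Lemma 3.4 also shows that the other times are covered by boundedly many arcs with $\rho<\mathfrak m_i/K$. So the bound holds on arcs with $\rho\le A\mathfrak m_i$.

Now take $A$ from Lemma 3.6. If $\mathfrak m_{i+1}\le KA\mathfrak m_i$, we have already proved the case $i+1$. Otherwise an arc with $\rho<\mathfrak m_{i+1}/K$ splits into boundedly many arcs, each of which satisfies $\rho\le A\mathfrak m_i$ or lies in a zone. This completes the induction on $i$.

Next we prove $(P_e)$. Decompose the given set into sheets and a smaller set, which we include in the $Y$ defining their tubes. Outside the half tubes, $(P_{e-1})$ applies. Inside, by $(*)$, it suffices to bound the integral near a single sheet, over the times when $|\nabla_x\phi|\le1/\rho$. At those times
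$$|\dot\phi|\le C(I+|\dot\Psi_2|)$$
for a suitable initial set of scales and a bounded definable map $\Psi_2(a)$. In the zones, this follows from Corollary 2.4(1) in polar coordinates and Lemma 2.2. Where $\rho/\mathfrak m\in[1/K,K]$, it follows from Corollary 2.4(1) with fibre variable $\nu/\mathfrak m$. This proves $(P_e)$.

Thus $(P_{d-1})$ holds, and so $(*)$ holds for sheets of codimension one. On such a sheet we may assume that trajectories cross each component of $Z\setminus Y$ in a fixed direction. An arc in the tube then crosses $Z$ at most once. Hence a generic trajectory meets any given nowhere dense definable set at most $C$ times.

Finally we remove genericity. Every definable set is a finite Boolean combination of closed ones, so we may assume that $\Sigma$ is closed and nonempty. Add a coordinate $c$ on which $g$ does not depend, and apply the preceding bound to the set $\{\operatorname{dist}((t,x),\Sigma)=c\}$. Suppose that some trajectory alternates $m$ times between $\Sigma$ and its complement. Then all nearby trajectories meet this set at least $m$ times, for all $c$ in some open interval. Some of them are generic, so $m\le C$. ∎

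## 4. A maximum principle for pairs of trajectories

Let $V=-\nabla g$, let $\Phi_t$ be its flow, and write $x_t=\Phi_t(x)$. For $\gamma\in\mathbb R$ and $t\ge1$ put
$$V_\gamma(t,x)=V(x)+\gamma x/t,\qquad L_\gamma=d_xV_\gamma.$$
The matrix $L_\gamma$ is symmetric. We consider two kinds of curves.

- A *$\gamma$-difference* is $\xi=t^\gamma(y_t-x_t)$. It satisfies $\dot\xi=t^\gamma\big(V_\gamma(t,y_t)-V_\gamma(t,x_t)\big)$.
- A *$\gamma$-variation* along $x_t$ is $\xi=t^\gamma d_x\Phi_t(w)$. It satisfies $\dot\xi=L_\gamma\xi$.

**Lemma 4.1.** *There is $N_\gamma$ such that every $\gamma$-difference and every $\gamma$-variation satisfies $\int|\dot\xi|\,dt\le N_\gamma\sup|\xi|$ on every compact interval of $[1,\infty)$.*

*Proof.* Apply Proposition 3.1 to the function $g(x)+g(y)$ and to the sets where one coordinate of $V_\gamma(t,y)-V_\gamma(t,x)$ is positive. It shows that each coordinate of a difference has boundedly many intervals of monotonicity. Variations are $C^1$ limits of rescaled differences. ∎

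**Theorem 4.2.** *Let $H\subset O$ be definable and $\gamma\in\mathbb R$. There is a finite definable partition of $[1,\infty)\times H$, compatible with $\{\det L_\gamma=0\}$, and for each piece a pair of complementary orthogonal projections $P^\pm$, such that*
$$\sup_{[t_0,t_1]}|\xi|^2\le2|P^-\xi(t_0)|^2+2|P^+\xi(t_1)|^2\tag{4.1}$$
*in each of the following cases.*

1. *$\xi$ is a $\gamma$-variation along a trajectory which stays in the piece during $[t_0,t_1]$.*
2. *$\xi$ is the $\gamma$-difference of two such trajectories, and $L_\gamma$ is invertible on the piece.*

*Proof.* Put $\varepsilon=1/(4N_\gamma)$. Note that $N_\gamma$ does not depend on any partition. Let $P^-(t,x)$ and $P^+(t,x)$ be the spectral projections of $L_\gamma$ for its negative and nonnegative eigenvalues. Choose the partition so that on each piece they are within $\varepsilon/4$ of fixed projections $P^\pm$. We claim that, after a refinement,
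$$\pm\langle P^\pm\xi,\dot\xi\rangle\ge-\varepsilon|\xi||\dot\xi|.\tag{4.2}$$
For variations this is immediate.

For differences, cover $\mathbb R^d$ by finitely many closed convex polyhedral cones of angular diameter less than $\varepsilon/4$. Apply Lemma 2.5, with parameter $t$, to the functions $l(x)$ and $l(V_\gamma(t,x))$, where $l$ runs over the linear forms defining these cones.

Let $(t,x)\ne(t,y)$ lie in one piece. Choose cones $\mathcal C_1\ni y-x$ and $\mathcal C_2\ni V_\gamma(t,y)-V_\gamma(t,x)$. Every point $c$ of the path from $x$ to $y$ satisfies
$$c-x\in\mathcal C_1,\qquad V_\gamma(t,c)-V_\gamma(t,x)\in\mathcal C_2.$$
Let $\zeta$ be a limit of $(c-x)/|c-x|$ as $c\to x$. Then $\zeta\in\mathcal C_1$, and $L_\gamma(t,x)\zeta$ is a nonzero vector of $\mathcal C_2$. We have $\pm\langle P^\pm(t,x)\zeta,L_\gamma\zeta\rangle\ge0$. The directions of $\xi$ and $\dot\xi$ are within $\varepsilon/4$ of those of $\zeta$ and $L_\gamma\zeta$, so (4.2) follows.

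Now integrate (4.2) from $t_0$ to $t$ for $P^-$, and from $t$ to $t_1$ for $P^+$. By Lemma 4.1,
$$|\xi(t)|^2\le|P^-\xi(t_0)|^2+|P^+\xi(t_1)|^2+2\varepsilon N_\gamma\sup|\xi|^2.$$
Since $2\varepsilon N_\gamma=1/2$, this proves (4.1). ∎

## 5. The vanishing spine is Lagrangian

Let $(X,0)\subset(\mathbb C^M,0)$ be a complex analytic germ of pure dimension $n+1$. Let $f:(X,0)\to(\mathbb C,0)$ be holomorphic, and assume that $X^*=X\setminus f^{-1}(0)$ is smooth. Fix a real analytic Kähler form $\omega$ near $0\in\mathbb C^M$. We take a small representative, so that $f$ is a submersion on $X^*$.

### 5.1. The collapsing map

The symplectic orthogonal of a fibre is its metric orthogonal. So the horizontal lifts of rays are the gradient trajectories of $g=|f|^2$ on $X^*$.

These trajectories fit into the setting of Sections 3 and 4. By the Janet–Cartan theorem [Jan26, Car27], a neighbourhood of $0\in\mathbb C^M$ embeds analytically and isometrically in some $\mathbb R^d$. Extend $g$ to a definable tubular neighbourhood $O$ of $X^*$ by composing it with the nearest point projection. Along $X^*$, the Euclidean gradient of the extension is the intrinsic gradient. We also extend a primitive $\varpi$ of $\omega$ smoothly to a ball of $\mathbb R^d$, and keep writing $\omega=d\varpi$.

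The subanalytic Łojasiewicz inequality [Kur98] gives $|\nabla g|\ge c\,g^\mu$ for small $g$, with $c>0$ and $1/2<\mu<1$. So a trajectory starting at $x\in X^*$ near $0$ has length at most $Cg(x)^{1-\mu}$. It exists for all $t\ge0$, because $|\nabla g|^2\le Cg$ on $X^*$. Since $\dot g\le-c^2g^{2\mu}$, there is $\gamma_*>0$ such that
$$\int_t^\infty|V(x_s)|\,ds\le Ct^{-\gamma_*}.\tag{5.1}$$
Hence the *collapsing map* $\mathfrak c(x)=\lim_{t\to\infty}x_t\in f^{-1}(0)$ is defined and continuous, as in [HK15, PS23]. For small $\tau\ne0$, the *vanishing spine*
$$S_\tau=f^{-1}(\tau)\cap\mathfrak c^{-1}(0)$$
is compact.

**Definition 5.1.** A subset of a symplectic manifold is *countably Lagrangian* if it is a countable union of compact sets, each contained in a Lagrangian submanifold of class $C^1$.

**Theorem 5.2.** *For every small $\tau\ne0$, the vanishing spine $S_\tau$ is countably Lagrangian in $f^{-1}(\tau)$. In particular its Hausdorff dimension is at most $n$.*

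**Remark 5.3.** For plane curves and a generic metric, [PS23, Theorem A] gives more, namely a finite partition of the union of the spines into smooth strata. Theorem 5.2 removes the restrictions on the dimension, the metric and the ambient space. It applies at every point of $f^{-1}(0)$. So it also covers every fibre of the limit map of the gradient-Hamiltonian flow [Rua01, HK15], for any degeneration of smooth projective varieties with the Fubini–Study metric.

### 5.2. Proof of Theorem 5.2

Let $H=\{x\in X^*:\arg f(x)=\arg\tau\}$. The field $V$ is tangent to $H$ and spans the kernel of $\omega|_H$. By Cartan's formula, $\Phi_t$ preserves $\omega|_H$.

**Step 1. Uniformly contracted pieces.** Fix exponents
$$\gamma_*/2=\gamma_0>\gamma_1>\dots>\gamma_{2n+2}>0,$$
and $d+1$ further exponents in $(\gamma_0,\gamma_*)$. At each point, $L_\gamma$ is invertible for at least one of the latter. Take a common refinement of the partitions of Theorem 4.2 for all these exponents. Refine it again by Lemma 2.5, applied to $H$ and the coordinates of $x$ and $V(x)$.

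By Proposition 3.1 every trajectory eventually stays in one piece. So $S_\tau$ is the union of the countably many compact sets
$$A=\overline{\{x\in S_\tau:(t,x_t)\in\Sigma\text{ for all }t\ge T\}},$$
where $\Sigma$ is a piece and $T$ is a positive integer. We fix one of them. The estimates below are proved before taking the closure, and extend to it by continuity.

Take $\gamma\in(\gamma_0,\gamma_*)$ such that $L_\gamma$ is invertible on $\Sigma$. By (5.1), the $\gamma$-difference of two trajectories starting in $S_\tau$ tends to $0$. Letting $t_1\to\infty$ in (4.1), we get
$$|y_t-x_t|\le Ct^{-\gamma_0}|y-x|\qquad(x,y\in A,\ t\ge T).\tag{5.2}$$

**Step 2. Isotropic tangent spaces.** For $x\in A$ put
$$\mathcal E_i(x)=\Big\{w\in T_xf^{-1}(\tau):\ \sup_{t\ge T}t^{\gamma_i}|d\Phi_t(w)|<\infty\Big\}.$$
These vector spaces increase with $i$. They are isotropic, because
$$\omega(w,w')=\omega(d\Phi_tw,d\Phi_tw')\longrightarrow0.$$
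By (5.2), every limit at $x$ of secant directions of $A$ lies in $\mathcal E_0(x)$.

Inequality (4.1) for variations extends by continuity to all trajectories starting in $A$. If $w\in\mathcal E_i(x)$, its $\gamma_{i+1}$-variation tends to $0$. So $t^{\gamma_{i+1}}|d\Phi_tw|\le C|w|$ for $t\ge T$, uniformly in $x$. Therefore, as subsets of the tangent bundle,
$$\overline{\mathcal E_i}\subset\mathcal E_{i+1}.\tag{5.3}$$

Let $A'\subset A$ be closed and nonempty. Choose a nonempty relatively open $U\subset A'$ which minimizes the sum of the numbers $m_i=\max_U\dim\mathcal E_i$. Each $m_i$ is then attained on a dense subset of $U$. By (5.3), $\dim\mathcal E_{i+1}\ge m_i$ everywhere on $U$.

The $2n+3$ numbers $m_i$ are nondecreasing and lie between $0$ and $n$. So $m_i=m_{i+1}=m_{i+2}$ for some $i$. Over $U$, the family $\mathcal E_{i+1}=\mathcal E_{i+2}$ has constant dimension. It is closed by (5.3), and hence continuous.

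Call a compact subset of $A$ *good* if it carries a continuous field of isotropic subspaces containing $\mathcal E_0$. Let $A''$ be the union of all open subsets of $A$ which are covered by countably many good sets. By the Lindelöf property, $A''$ is itself so covered. If $A'=A\setminus A''$ were nonempty, the set $U$ found above would enlarge $A''$. So $A$ is a countable union of good sets.

**Step 3. The action.** Define the continuous function
$$\mathcal A(x)=-\int_0^\infty\varpi(V(x_t))\,dt.$$
For $x,y\in A$ put $\xi=y_t-x_t$ and
$$\mathcal D(t)=\int_{[x_t,y_t]}\varpi-\mathcal A(y_t)+\mathcal A(x_t),$$
where the integral is over the straight segment in $\mathbb R^d$. We claim that
$$\mathcal D(0)=o(|y-x|^2)\quad\text{uniformly on }A.\tag{5.4}$$

Differentiation gives
$$\dot{\mathcal D}=\int_0^1\omega_{x_t+s\xi}\big(V(x_t)+s\dot\xi,\ \xi\big)\,ds=\omega_{x_t}(V(x_t),\xi)+O\big(|\xi||\dot\xi|+|V(x_t)||\xi|^2\big).$$
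For $t\ge T$, let $c$ be the path in $H$ from $x_t$ to $y_t$ given by Lemma 2.5. Along it, $|c-x_t|\le|\xi|$ and $|V(c)-V(x_t)|\le|\dot\xi|$. Its length is at most $C|\xi|$, because in a definable family of paths each coordinate has boundedly many intervals of monotonicity. Since $V$ lies in the kernel of $\omega|_H$,
$$0=\int_c\omega(V,\cdot)=\omega_{x_t}(V(x_t),\xi)+O\big(|\xi||\dot\xi|+|V(x_t)||\xi|^2\big).$$
Subtract the two formulas, and integrate using $\mathcal D(\infty)=0$. By Lemma 4.1, (5.1) and (5.2),
$$|\mathcal D(t)|\le C\sup_{s\ge t}|\xi(s)|^2\le Ct^{-2\gamma_0}|y-x|^2.$$

Next, join nearby points $x,y$ by a short geodesic of $f^{-1}(\tau)$. If the segment in the definition of $\mathcal D(t)$ is replaced by the image of this geodesic under $\Phi_t$, the result does not depend on $t$, by Stokes' theorem in $H$. The area between a short smooth curve and its chord is cubic in the length. So $|\mathcal D(t)-\mathcal D(0)|\le C_t|y-x|^3$. Choosing first $t$ large and then $|y-x|$ small proves (5.4).

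**Step 4. Lagrangian graphs.** Let $A_1$ be a good set and $x^0\in A_1$. Near $x^0$, complete its field of isotropic subspaces to a continuous field of Lagrangian subspaces. Take Darboux coordinates $(q,p)$ on $f^{-1}(\tau)$ in which the subspace at $x^0$ is $\{dp=0\}$. The subspace at $x$ is then the graph of a symmetric matrix $B_x$, continuous in $x$.

All limits of secants lie in these subspaces. So on a small compact neighbourhood of $x^0$ in $A_1$, the map $q$ is bi-Lipschitz and, uniformly,
$$p_y-p_x=B_x(q_y-q_x)+o(|q_y-q_x|).$$
Write $\varpi=p\,dq+d\varphi$ on the fibre, and put $h=\mathcal A-\varphi$. In (5.4) we may use the segment of the Darboux chart, at the cost of a cubic error. This gives
$$h(y)-h(x)=\tfrac12\langle p_x+p_y,\ q_y-q_x\rangle+o(|q_y-q_x|^2).$$

These two formulas are Whitney's compatibility conditions for the $2$-jet $(h,p,B)$ on a compact subset of $q$-space. By Whitney's extension theorem [Whi34], it is the $2$-jet of a $C^2$ function $\tilde h$ on $\mathbb R^n$. The graph of $d\tilde h$ is a $C^1$ Lagrangian submanifold which contains a neighbourhood of $x^0$ in $A_1$. Finitely many such neighbourhoods cover $A_1$. ∎

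## 6. Vanishing cycles and tête-à-tête twists

Assume now that $n\ge1$, that $X\setminus\{0\}$ is smooth, and that $f$ is a submersion there. This covers isolated hypersurface singularities, and all smoothings of isolated singularities. Let $F_0$ be the intersection of $f^{-1}(0)$ with a small closed ball, and put
$$F_\tau=f^{-1}(\tau)\cap\mathfrak c^{-1}(F_0).$$
A *spine* of a compact manifold is a compact subset whose complement is an open collar of the boundary.

**Theorem 6.1.** *For small $\tau\ne0$, the set $F_\tau$ is a Milnor fibre of $f$, and the following hold.*

1. *$S_\tau$ is a countably Lagrangian spine of $F_\tau$, and $\mathfrak c:F_\tau\setminus S_\tau\to F_0\setminus\{0\}$ is a symplectomorphism.*
2. *Every class in $H_n(F_\tau;\mathbb Z)$ comes from a unique Borel–Moore class on $S_\tau$. A dense open subset of the support of this class is a $C^1$ Lagrangian submanifold.*
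3. *If $H_n(F_\tau;\mathbb Z)\ne0$, then $S_\tau$ has Hausdorff and topological dimension exactly $n$. This holds for every isolated hypersurface singularity.*

*Proof.* The horizontal lift of the constant vector field $-\tau$ is smooth on $X\setminus\{0\}$. Outside $S_\tau$, the map $\mathfrak c$ is its time-one map, and so is symplectic. The length estimate of Section 5.1 shows that the backward flow from $F_0\setminus\{0\}$ is defined up to time one. So $\mathfrak c$ is a symplectomorphism onto $F_0\setminus\{0\}$.

Near $\partial F_0$ its inverse tends smoothly to the identity as $\tau\to0$. Hence $F_\tau$ differs from the usual Milnor fibre by a small isotopy of the boundary. The conic structure theorem [Mil68] gives $F_0\setminus\{0\}\cong\partial F_0\times(0,1]$. With Theorem 5.2, this proves (1).

Thus $S_\tau$ is a decreasing intersection of compact deformation retracts of $F_\tau$, and its Čech cohomology is that of $F_\tau$. Since $\dim S_\tau\le n$, the groups
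$$H_n^{BM}(U)=\operatorname{Hom}(H^n_c(U),\mathbb Z)$$
form a sheaf on $S_\tau$ [Bre97, Ch. V], whose group of global sections is $H_n(F_\tau;\mathbb Z)$.

Let $P$ be the support of a section. By the exact sequence of compactly supported cohomology, the section comes from a class on $P$. By Theorem 5.2 and Baire's theorem, every nonempty open subset of $P$ contains a nonempty open set $U$ which is a closed subset of an open $C^1$ Lagrangian ball. If $U$ were a proper subset of that ball, then $H_c^n(U)=0$, and the class would vanish on $U$. So $U$ is the whole ball. This proves (2).

Part (3) follows from (1) and (2), and from the positivity of the Milnor number [Mil68]. ∎

The maps $\mathfrak c$ trivialize the Milnor fibration symplectically outside the spines. A *symplectic monodromy* is a map $\Theta_1$, where $\Theta_s:F_\tau\to F_{\exp(2\pi is)\tau}$ is a smooth family of symplectomorphisms, $\Theta_0$ is the identity, and $\mathfrak c\circ\Theta_s=\mathfrak c$ near the boundary.

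In [AFPP21] the complement of a tête-à-tête graph is a union of cylinders. The tête-à-tête property says that certain rotations of these cylinders fit together along the graph. This formulation makes sense in any dimension.

**Definition 6.2.** Let $S$ be a spine of a compact symplectic manifold $F$. A *tête-à-tête structure* is a continuous function $\mathsf H\ge0$ on $F$, vanishing exactly on $S$ and smooth elsewhere, such that:

- its Hamiltonian flow $\mathsf w_s$ on $F\setminus S$ is periodic;
- $\mathsf w_1$ extends to a symplectomorphism of $F$ of finite order.

Let $\beta$ be a smooth function which equals $1$ near $0$ and vanishes near the values of $\mathsf H$ on $\partial F$. The *tête-à-tête twist* is the extension to $F$ of $x\mapsto\mathsf w_{\beta(\mathsf H(x))}(x)$.

The twist is symplectic, because outside $S$ it is the time-one map of a function of $\mathsf H$. It has finite order near $S$, and its support can be placed in any neighbourhood of $S$.

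**Theorem 6.3.** *Let $f$ be a weighted homogeneous polynomial on $\mathbb C^{n+1}$ with an isolated singularity, and take the Euclidean metric. Then the countably Lagrangian spine $S_\tau$ has a tête-à-tête structure whose twist is a symplectic monodromy of $f$.*

*Proof.* Let $R_s(z)=(e^{2\pi iw_js}z_j)_j$, with positive rational weights such that $f(R_sz)=e^{2\pi is}f(z)$. These maps are isometries preserving $|f|$, so they commute with $\mathfrak c$. Put
$$\mathsf H=\Big(\pi\sum_jw_j|z_j|^2\Big)\circ\mathfrak c.$$
By Theorem 6.1, its flow on $F_\tau\setminus S_\tau$ is $\mathsf w_s=\mathfrak c^{-1}\circ R_s\circ\mathfrak c$. This flow is periodic. The map $\mathsf w_1$ is the restriction of $R_1$, which has finite order and preserves $F_\tau$. So $\mathsf H$ is a tête-à-tête structure.

Define
$$\Theta_s(x)=R_s\big(\mathsf w_{-s(1-\beta(\mathsf H(x)))}(x)\big).$$
This is a family of symplectomorphisms, equal to $R_s$ near $S_\tau$. It satisfies $\mathfrak c\circ\Theta_s=\mathfrak c$ near the boundary, and $\Theta_1$ is the twist. ∎

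The description of this monodromy by the circle action is classical; see [Sei00]. Theorem 5.2 supplies the Lagrangian spine along which the twist takes place.

**Example 6.4.** Let $f=z_0^{a_0}+\dots+z_n^{a_n}$ with all $a_j\ge2$, and let $\tau>0$. Over the positive real axis the horizontal lifts are the trajectories of $-\nabla\operatorname{Re}f$, and this system splits into the equations $\dot z_j=-a_j\bar z_j^{\,a_j-1}$. Therefore
$$S_\tau=\Big\{z:\ z_j^{a_j}\ge0\text{ for all }j,\ \ \sum_jz_j^{a_j}=\tau\Big\}.$$
This is the Pham spine. For $n=1$ it is the complete bipartite graph $K_{a_0,a_1}$ of [AFPP21]. When all $a_j=2$ it is the vanishing sphere, $R_1$ is the antipodal map, and the twist is the Dehn twist.
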